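\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Id}{\mathrm{d}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A diamagnetic inequality for interacting fermions}
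\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A magnetic field cannot lower the energy of spinless bosons, however they interact. For fermions this is false. We prove that it becomes true once the mass is multiplied by an absolute constant: the ground state energy and the free energy of $N$ fermions in an arbitrary magnetic field are at least those of $N$ heavier fermions without field. The constant is independent of the particle number, the dimension, the temperature, the field and the $N$-body potential. The proof compares both systems with bosons that repel their nearest neighbours through an inverse-square potential. As applications, we transfer arbitrary many-body Hardy inequalities to the magnetic case and characterize the $N$-particle densities of fermionic states with finite kinetic energy.
\end{abstract}
\maketitle

\section{Introduction}

Few statements about quantum systems hold for all interactions at once. One of them is the universal diamagnetism of bosons, due to Simon \cite{Si76}: for any potential $V(x_1,\dots,x_N)$, the ground state energy and the free energy of
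\[
\sum_{j=1}^N\big(-\ii\nabla_j-A(x_j)\big)^2+V(x_1,\dots,x_N)
\]
on symmetric functions are smallest for $A=0$. In the Feynman--Kac--It\^o formula the vector potential $A$ only contributes a phase, its line integral along the paths, and all other weights are positive \cite{Si05}. As a result, every lower bound on the energy of bosons is also a lower bound in every magnetic field.\medskip

For fermions a path carries the sign of a permutation as well, and a magnetic phase can cancel this sign. The inequality then fails, already for two particles in a harmonic trap (Example~\ref{ex}). On a half-filled square lattice the energy is even minimized by the largest possible flux \cite{Li}. See \cite{AHS,ELV,Er} for further discussion. This leaves the problem of how badly diamagnetism can fail. \emph{Is the energy of fermions in a magnetic field controlled by that of fermions without field, uniformly in the field, the interaction and the number of particles?}\medskip

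For particles that do not interact, the energy is a sum of eigenvalues, and many bounds on such sums survive in a magnetic field. This is so for the Lieb--Thirring inequalities \cite{AHS,LW,HLW} and, if the field is constant, for the Li--Yau inequality \cite{ELV}. Rozenblum \cite{Ro} and Frank \cite{Fr} showed that power-type eigenvalue bounds pass, with a larger constant, from a positivity preserving semigroup to any semigroup that it dominates. Gallot and Meyer \cite{GM} compared the spectra of Laplacians on vector bundles with scalar ones. These methods do not answer the question above. Applied on the $N$-particle configuration space, they compare fermions with bosons and so discard the Pauli principle.\medskip

For interacting fermions, magnetic lower bounds have been proved model by model, usually by a reduction to the Lieb--Thirring inequality. A recent example is the work of Reuvers, Solovej and Stuart \cite{RSS} on the stability of matter in gauge fields. We know of no earlier comparison between fermions with and without field that holds for general interactions.\medskip

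Our main result, Theorem~\ref{main}, answers the question affirmatively. There is an absolute constant $\kappa>0$ such that, with both traces taken over antisymmetric functions,
\[
\tr\exp\Big(-\beta\Big[\sum_{j}(-\ii\nabla_j-A(x_j))^2+V\Big]\Big)\le\tr\exp\Big(-\beta\Big[-\kappa\sum_j\Delta_j+V\Big]\Big),
\]
and the corresponding inequality holds for the ground state energies. The potential $V$ is only required to be measurable and symmetric, and $A$ to be locally square integrable. There is no error term and no prefactor. Our value $\kappa=10^{-5}$ is surely far from optimal, and we do not determine the best one.\medskip

The link between the two sides is the potential $W=\sum_j r_j^{-2}$, where $r_j$ is the distance from the $j$-th particle to its nearest neighbour. We prove two facts about it. First, a bosonic state can be turned into a mixed fermionic state with exactly the same $N$-particle density, and the increase of kinetic energy is exactly a multiple of the expectation of $W$. For this we use Slater determinants of bump functions with disjoint supports. Such determinants, with bumps of a fixed width, were used by Lewin \cite{Le} to build states with a prescribed one-particle density. Here the widths depend on the configuration, and the determinant acts as a vector-valued phase.\medskip

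Second, the magnetic kinetic energy of fermions dominates a multiple of $W$. For $A=0$ in three dimensions this is an inequality of Lieb and Yau \cite{LY}, whose forerunner is due to Dyson and Lenard \cite{DL}. In dimensions $d\ge3$ we follow the established method of freezing a part of the particles \cite{LeL,LY}, in the randomized form also used in \cite{RSS}, and we track the dependence on $d$. In the plane there is no one-particle Hardy inequality, and the usual substitute for fermions \cite{HHLT} rests on a parity of the relative angular momentum, which a magnetic flux can shift. We replace it by an exchange of two particles along a tree. Such an exchange produces the fermionic sign but no magnetic phase.\medskip

Section~\ref{sett} contains the operator theoretic setting and what the classical diamagnetic inequality says about fermions. In Section~\ref{conf} we construct the exchange path and the vector-valued phase. The main theorem is stated and proved in Section~\ref{haupt}, and Section~\ref{appl} treats applications. The results that we quote from the literature are collected in the appendices.

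\section{Many-body magnetic Schr\"odinger operators}\label{sett}

In this section we define energies and partition functions variationally, so that no regularity of the potential is needed.

\subsection{Quadratic forms}

On the real line every vector potential can be gauged away, and for one particle the statistics play no role. We therefore \emph{assume} $d\ge2$ and $N\ge2$ throughout. Points of $\R^{dN}$ are written as $X=(x_1,\dots,x_N)$ with $x_j\in\R^d$. The subspaces of $L^2(\R^{dN})$ of antisymmetric and of symmetric functions are denoted by $\HH_\F$ and $\HH_\B$. Spin is added in Section~\ref{spin}.

A \emph{vector potential} is a function $A\in L^2_{\rm loc}(\R^d;\R^d)$. We write $D=-\ii\nabla-A$, and $D_j$ for this operator acting on $x_j$. Let
\[
H^1_A:=\{\Psi\in L^2(\R^{dN})\mid D_j\Psi\in L^2\text{ for all }j\},\qquad T_A(\Psi):=\sum_{j=1}^N\|D_j\Psi\|^2 .
\]
For $A=0$ this space is the Sobolev space $H^1=H^1(\R^{dN})$. For a function $U$ on $\R^{dN}$ we abbreviate $\av{U}_\Psi:=\int U|\Psi|^2$.

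\subsection{Potentials and partition functions}

A \emph{potential} is a measurable function $V:\R^{dN}\to\R\cup\{+\infty\}$ which is invariant under permutations of the particles. It may contain external potentials, walls, hard cores and interactions among any number of particles. For $\sharp\in\{\F,\B\}$ put
\[
\DD_\sharp(A,V):=\{\Psi\in\HH_\sharp\cap H^1_A\mid\av{V_+}_\Psi<\infty\}.
\]
On this space $\kappa T_A(\Psi)+\av V_\Psi$ is well defined in $[-\infty,\infty)$ for every $\kappa>0$.

\begin{definition}
The \emph{ground state energy} and the \emph{partition function} at inverse temperature $\beta>0$ are
\begin{align*}
E_\sharp(\kappa T_A+V)&:=\inf\{\kappa T_A(\Psi)+\av V_\Psi\mid\Psi\in\DD_\sharp(A,V),\ \|\Psi\|=1\},\\
Z_\sharp(\kappa T_A+V)&:=\sup\sum_k\exp\big(-\beta[\kappa T_A(\Psi_k)+\av V_{\Psi_k}]\big)\in[0,\infty],
\end{align*}
where the supremum is over all finite orthonormal families $(\Psi_k)$ in $\DD_\sharp(A,V)$.
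\end{definition}

The number $\beta$ is arbitrary but fixed, and we omit it from the notation. By monotone convergence,
\begin{equation}\label{cut}
\begin{aligned}
E_\sharp(\kappa T_A+V)&=\inf_nE_\sharp\big(\kappa T_A+\max\{V,-n\}\big),\\
Z_\sharp(\kappa T_A+V)&=\sup_nZ_\sharp\big(\kappa T_A+\max\{V,-n\}\big).
\end{aligned}
\end{equation}
If $V$ is bounded below, the form $\kappa T_A+V$ is closed on $\DD_\sharp(A,V)$. It defines a self-adjoint operator $H$ in the closure of this space, and we extend $\e^{-\beta H}$ by zero to $\HH_\sharp$. Then
\begin{equation}\label{trace}
Z_\sharp(\kappa T_A+V)=\tr\e^{-\beta H}.
\end{equation}
Indeed, Jensen's inequality gives ``$\le$''. If the spectrum of $H$ is discrete, the eigenfunctions give equality. Otherwise $H$ is bounded on an infinite-dimensional spectral subspace and both sides are infinite.

The following standard example shows that some loss is unavoidable for fermions.

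\begin{example}\label{ex}
Let $N=2$ and $V=|x_1|^2+|x_2|^2$. Let $A(x)=\frac b2(-x^2,x^1,0,\dots,0)$, where $x^k$ are the coordinates of $x$, and put $\Omega=(1+b^2/4)^{1/2}$. The operator $D^2+|x|^2$ has the eigenvalues $2\Omega(m+1)-bm+d-2$, $m=0,1,\dots$. Filling $m=0$ and $m=1$ at $b=1/\sqrt2$ gives
\[
E_\F(T_A+V)\le 2d-4+4\sqrt2<2d+2,\qquad\text{whereas}\qquad E_\F(\kappa T_0+V)=(2d+2)\sqrt\kappa .
\]
So $E_\F(T_A+V)\ge E_\F(\kappa T_0+V)$ forces $\kappa<1$ in every dimension, and $\kappa\le8/9$ for $d=2$.
\end{example}

\subsection{Domination by bosons}

The classical diamagnetic inequality removes the magnetic phase and the fermionic sign together.

\begin{lemma}\label{dom}
For every $\kappa>0$ and every potential $U$ that is bounded below,
\[
Z_\F(\kappa T_A+U)\le Z_\B(\kappa T_0+U).
\]
\end{lemma}

\begin{proof}
Consider the form $\kappa T_A+U$ in all of $L^2(\R^{dN})$, and let $S_A$ be its semigroup at time $\beta/2$. This form is the increasing limit of the forms $\kappa T_A+\min\{U,n\}$. Theorems~\ref{basic}(c) and~\ref{mono} thus give
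\[
|S_A\Psi|\le S_0|\Psi|\qquad\text{for all }\Psi\in L^2(\R^{dN}).
\]
Both operators commute with permutations. By \eqref{trace}, the two partition functions are the squared Hilbert--Schmidt norms of $S_A$ on $\HH_\F$ and of $S_0$ on $\HH_\B$.

Let $\mathcal C$ be the set of configurations whose first coordinates satisfy $x^1_1<\dots<x^1_N$. Restriction to $\mathcal C$, multiplied by $\sqrt{N!}$, maps each of $\HH_\F$ and $\HH_\B$ unitarily onto $L^2(\mathcal C)$. Since $|\Psi|\in\HH_\B$ for $\Psi\in\HH_\F$, our two operators become operators $S$ and $S'$ in $L^2(\mathcal C)$ with $|Sf|\le S'|f|$. For normalized indicator functions $\chi_k$ of finitely many disjoint sets we get
\[
\sum_{k,l}|\av{\chi_k,S\chi_l}|^2\le\sum_{k,l}\av{\chi_k,S'\chi_l}^2\le\|S'\|_{\rm HS}^2 .
\]
Using dyadic cubes, we can let the span of the $\chi_k$ increase to a dense subspace. Hence $\|S\|_{\rm HS}\le\|S'\|_{\rm HS}$.
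\end{proof}

\section{Two constructions on configuration space}\label{conf}

Let $\Sigma\subset\R^{dN}$ be the null set of configurations in which two particles coincide. We put
\[
r_j(X):=\min_{k\ne j}|x_j-x_k|,\qquad W(X):=\sum_{j=1}^N\frac1{r_j(X)^2}.
\]
The first construction below detects the fermionic sign in the presence of a field. The second creates this sign in the absence of a field.

\subsection{An exchange without magnetic phase}

In this subsection we identify $\R^2$ with $\IC$. Two particles can trade places on a T-shaped tree if one of them waits in the side branch while the other passes. This manoeuvre is familiar from quantum statistics on graphs and wire networks \cite{HKR,Al}. For us its merit is that every edge is traversed equally often in both directions.

Define three polygonal paths and three points in $\IC$ by
\begin{align*}
\Gamma_1&=[-\tfrac12,0]\cup[0,\tfrac\ii2],&\Gamma_2&=[\tfrac12,-\tfrac12],&\Gamma_3&=[\tfrac\ii2,0]\cup[0,\tfrac12],\\
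b_1&=\tfrac12,&b_2&=\tfrac\ii2,&b_3&=-\tfrac12 .
\end{align*}
In step $k$ one particle moves along $\Gamma_k$ while the other rests at $b_k$. Each path has length one, and
\begin{equation}\label{geo}
|a|\le\tfrac12,\qquad\tfrac12\le|a-b_k|\le1\qquad\text{for }a\in\Gamma_k .
\end{equation}

\begin{lemma}\label{tree}
Let $A$ be smooth, let $\psi\in C^1(\IC\times\IC)$ be antisymmetric, and put $h(p,q):=|D_p\psi(p,q)|$. Let $x\ne y$, $m=(x+y)/2$ and $v=y-x$. Then
\[
\frac{2|\psi(x,y)|}{|x-y|}\le\sum_{k=1}^3\int_{\Gamma_k}h(m+av,\,m+b_kv)\,|\Id a| .
\]
\end{lemma}

\begin{proof}
Let $\tau(p,p')=\exp(-\ii\int_{[p,p']}A\cdot\Id l)$, the line integral being taken along the oriented segment. The fundamental theorem of calculus gives
\[
|\tau(p,p')f(p')-f(p)|\le\int_{[p,p']}|Df|\qquad\text{for }f\in C^1(\IC).
\]
Put $z=m+\ii v/2$ and
\[
\tau_1=\tau(x,m)\tau(m,z),\qquad\tau_2=\tau(y,x),\qquad\tau_3=\tau(z,m)\tau(m,y).
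\]
Then
\begin{align*}
|\tau_1\psi(z,y)-\psi(x,y)|&\le\int_{[x,m]\cup[m,z]}h(p,y)\,|\Id p|,\\
|\tau_2\psi(z,x)-\psi(z,y)|&\le\int_{[y,x]}h(p,z)\,|\Id p|,\\
|\tau_3\psi(y,x)-\psi(z,x)|&\le\int_{[z,m]\cup[m,y]}h(p,x)\,|\Id p|,
\end{align*}
where the second line uses $\psi(z,p)=-\psi(p,z)$. The sum of the left sides is at least $|\tau_1\tau_2\tau_3\psi(y,x)-\psi(x,y)|$. As $m$ lies on $[x,y]$, we have $\tau_1\tau_3=\tau(x,y)$ and so $\tau_1\tau_2\tau_3=1$. By antisymmetry the sum is therefore at least $2|\psi(x,y)|$. Substituting $p=m+av$ on the right finishes the proof.
\end{proof}

\subsection{A vector-valued antisymmetric phase}

In one dimension, multiplication by $\prod_{j<k}\operatorname{sgn}(x_j-x_k)$ turns impenetrable bosons into fermions \cite{Gi}. For $d\ge2$ we use a unit vector in a Hilbert space in place of this sign. Put
\[
C_d:=\tfrac52\,d(d+4).
\]

\begin{prop}\label{phase}
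There are real, antisymmetric, locally Lipschitz functions $w_1,w_2,\dots$ on $\R^{dN}\setminus\Sigma$ such that, almost everywhere,
\[
\sum_mw_m^2=1,\qquad\sum_mw_m\nabla w_m=0,\qquad\sum_m|\nabla w_m|^2=C_dW .
\]
\end{prop}

\begin{proof}
Let $g(y)=c\,(1-4|y|^2)_+$ be normalized in $L^2(\R^d)$, and let $\Lambda g=y\cdot\nabla g+\frac d2g$. In polar coordinates one finds $\|\nabla g\|^2=2d(d+4)$ and $\|y\cdot\nabla g\|^2=d(d+2)/2$. Since $\av{g,y\cdot\nabla g}=-d/2$, this gives $\|\Lambda g\|^2=d(d+4)/4$, so that
\begin{equation}\label{Cd}
\|\nabla g\|^2+2\|\Lambda g\|^2=C_d .
\end{equation}
The functions $g,\Lambda g,\partial_1g,\dots,\partial_dg$ are mutually orthogonal.

Write $f_{a,r}(y)=r^{-d/2}f((y-a)/r)$. As $g$ belongs to $H^1(\R^d)$ and has compact support, the map $(a,r)\mapsto g_{a,r}$ is continuously differentiable from $\R^d\times(0,\infty)$ to $L^2(\R^d)$, with
\begin{equation}\label{der}
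\partial_{a^k}g_{a,r}=-r^{-1}(\partial_kg)_{a,r},\qquad\partial_rg_{a,r}=-r^{-1}(\Lambda g)_{a,r}.
\end{equation}
For $X\notin\Sigma$ let $\zeta_j(X):=g_{x_j,r_j(X)}$. This function lies in $L^2(B_j)$, where $B_j$ is the open ball of radius $r_j/2$ about $x_j$. These balls are disjoint, because $r_j/2+r_k/2\le|x_j-x_k|$. Hence the Slater determinant
\[
w(X):=\zeta_1(X)\wedge\dots\wedge\zeta_N(X)=(N!)^{-1/2}\det\big[\zeta_j(X)(y_k)\big]_{j,k}
\]
is a unit vector in the real Hilbert space $\mathcal K$ of square integrable functions of $(y_1,\dots,y_N)$. A permutation of the $x_j$ permutes the $\zeta_j$, so $w$ is antisymmetric in $X$. It is locally Lipschitz, since the $r_j$ are.

The configurations in which every particle has a unique nearest neighbour form an open set of full measure. On this set $r_j$ is smooth and $|\nabla r_j|^2=2$, the gradient being taken in $\R^{dN}$. If $\partial$ is a partial derivative with respect to a coordinate of $X$, then
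\[
\partial w=\sum_j\zeta_1\wedge\dots\wedge\partial\zeta_j\wedge\dots\wedge\zeta_N .
\]
By \eqref{der}, $\partial\zeta_j$ lies in $L^2(B_j)$ and is orthogonal to $\zeta_j$. The summands are therefore orthogonal to each other and to $w$, and the $j$-th one has norm $\|\partial\zeta_j\|$. Summing over all $dN$ partial derivatives and using \eqref{der} and \eqref{Cd}, we obtain
\[
\av{w,\nabla w}=0,\qquad\|\nabla w\|^2=\sum_j\frac{\|\nabla g\|^2+|\nabla r_j|^2\|\Lambda g\|^2}{r_j^2}=C_dW .
\]
The components $w_m$ of $w$ in an orthonormal basis of $\mathcal K$ have the asserted properties.
\end{proof}

\begin{coro}\label{lift}
Let $u\in\HH_\B\cap H^1$ with $\av W_u<\infty$. Then $w_mu\in\HH_\F\cap H^1$ for all $m$, and
\[
\sum_m|w_mu|^2=|u|^2,\qquad\sum_mT_0(w_mu)=T_0(u)+C_d\av W_u .
\]
\end{coro}

\begin{proof}
Outside $\Sigma$ the product rule and Proposition~\ref{phase} give
\[
\sum_m|\nabla(w_mu)|^2=|\nabla u|^2+C_dW|u|^2 .
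\]
In particular $w_mu\in H^1(\R^{dN}\setminus\Sigma)$. The set $\Sigma$ is a finite union of subspaces of codimension $d\ge2$, so almost every line parallel to a coordinate axis misses it. The characterization of Sobolev functions by absolute continuity on lines now shows $w_mu\in H^1(\R^{dN})$.
\end{proof}

\section{The diamagnetic inequality}\label{haupt}

\subsection{Statement}

Define
\[
K_2:=2066,\qquad K_d:=\frac{744}{d^2}\quad\text{for }d\ge3,\qquad\kappa_d:=\frac1{1+C_dK_d}.
\]
Then $\kappa_2=1/61981$ and $\kappa_d\ge1/4341$ for $d\ge3$. In particular $\kappa_d>10^{-5}$ in all dimensions.

\begin{thm}\label{main}\emph{(Diamagnetic inequality for fermions)}
Let $0<\kappa\le\kappa_d$. For every particle number $N$, every vector potential $A$, every potential $V$ and every $\beta>0$,
\begin{equation}\label{Z}
Z_\F(T_A+V)\le Z_\B(\kappa T_0+\kappa C_dW+V)\le Z_\F(\kappa T_0+V)
\end{equation}
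if $V$ is bounded below. For arbitrary $V$ one has
\begin{equation}\label{E}
Z_\F(T_A+V)\le Z_\F(\kappa T_0+V)\qquad\text{and}\qquad E_\F(T_A+V)\ge E_\F(\kappa T_0+V).
\end{equation}
\end{thm}

The main estimate behind it is the following.

\begin{thm}\label{hardy}\emph{(Nearest neighbour inequality)}
For every vector potential $A$ and all $\Psi\in\HH_\F\cap H^1_A$,
\[
\av W_\Psi\le K_d\,T_A(\Psi).
\]
\end{thm}

We proceed in three parts.
\begin{itemize}
\item[]\emph{Part 1:} We bound the partition function of bosons with the repulsion $C_dW$ by that of fermions (Proposition~\ref{BF}). This uses the phase of Proposition~\ref{phase}.
\item[]\emph{Part 2:} We prove Theorem~\ref{hardy}, first for $d\ge3$ and then for $d=2$. The planar case uses the exchange of Lemma~\ref{tree}.
\item[]\emph{Part 3:} We connect these two results through Lemma~\ref{dom}.
\end{itemize}

\begin{remark}
For $A=0$, inequality \eqref{Z} places a bosonic partition function, whose path integral has positive weights, between two fermionic ones that differ only in the mass. In this sense the Pauli principle is equivalent to the repulsion $W$ in every dimension $d\ge2$.
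\end{remark}

\subsection{From bosons to fermions}

\begin{prop}\label{BF}
For every $\kappa>0$ and every potential $V$ that is bounded below,
\[
Z_\B(\kappa T_0+\kappa C_dW+V)\le Z_\F(\kappa T_0+V).
\]
\end{prop}

\begin{proof}
Let $H$ be the fermionic operator of the form $\kappa T_0+V$. Let $(u_k)$ be a finite orthonormal family in $\DD_\B(0,\kappa C_dW+V)$. As $V$ is bounded below, both $\av W_{u_k}$ and $\av{V_+}_{u_k}$ are finite. By Corollary~\ref{lift}, the functions $w_mu_k$ belong to $\DD_\F(0,V)$, their squared norms sum to one over $m$, and
\[
\sum_m\big[\kappa T_0(w_mu_k)+\av V_{w_mu_k}\big]=\kappa T_0(u_k)+\av{\kappa C_dW+V}_{u_k}=:\varepsilon_k .
\]
So the sum over $m$ of the spectral measures of $H$ in the vectors $w_mu_k$ is a probability measure with mean $\varepsilon_k$. Jensen's inequality gives
\[
\e^{-\beta\varepsilon_k}\le\sum_m\|\e^{-\beta H/2}w_mu_k\|^2 .
\]
For $\Phi\in\HH_\F$, Bessel's inequality shows
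\[
\sum_{k,m}|\av{w_mu_k,\Phi}|^2=\sum_{k,m}|\av{u_k,w_m\Phi}|^2\le\sum_m\|w_m\Phi\|^2=\|\Phi\|^2 .
\]
With an orthonormal basis $(\Phi_l)$ of $\HH_\F$ we conclude that
\[
\sum_k\e^{-\beta\varepsilon_k}\le\sum_l\sum_{k,m}|\av{w_mu_k,\e^{-\beta H/2}\Phi_l}|^2\le\sum_l\|\e^{-\beta H/2}\Phi_l\|^2=\tr\e^{-\beta H}.
\]
The claim follows from \eqref{trace}.
\end{proof}

\subsection{Freezing half of the particles}

We turn to Theorem~\ref{hardy}. By Theorem~\ref{basic}(a) and antisymmetrization, the antisymmetric functions in $C_c^\infty(\R^{dN})$ are dense in $\HH_\F\cap H^1_A$. By Fatou's lemma it suffices to treat such a function $\Psi$. Then $T_A(\Psi)$ is continuous in $A\in L^2_{\rm loc}$, so we may also assume that $A$ is smooth. Moreover, $\Psi$ is Lipschitz and vanishes on $\Sigma$, whence
\begin{equation}\label{finite}
\av W_\Psi<\infty .
\end{equation}
We fix such $\Psi$ and $A$ until the end of Section~\ref{plane}, and write $\av{\,\cdot\,}=\av{\,\cdot\,}_\Psi$ and $T=T_A(\Psi)$.

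Let $J$ be a uniformly distributed random subset of $\{1,\dots,N\}$, and let $\IE$ denote the average over $J$. The \emph{frozen} particles form the set $X_J:=\{x_j\mid j\in J\}$. For a finite set $Y\subset\R^d$ and $y\in Y$ put
\[
R_y:=\tfrac12\dist(y,Y\setminus\{y\})\in(0,\infty].
\]
We use the conventions $\dist(x,\emptyset)=\infty$ and $1/\infty=0$. The volume of the unit ball is denoted by $\omega_d$, and $L_d$ is the constant of Theorem~\ref{LT}.

\begin{lemma}\label{split}
Let $F_Y:\R^d\to[0,\infty)$ be given for all finite sets $Y$, such that $F_Y(x)$ is jointly measurable in $x$ and the points of $Y$, and
\[
\int_{\R^d}F_Y^{1+d/2}\le M\sum_{y\in Y}R_y^{-2}.
\]
Then, for every $b>0$,
\[
\IE\sum_{i\notin J}\av{F_{X_J}(x_i)}\le\frac b2\,T+2L_dMb^{-d/2}\av W .
\]
\end{lemma}

\begin{proof}
Fix $J$ and distinct positions of the frozen particles, and put $Y=X_J$. As a function of the other variables, $\Psi$ is antisymmetric. On such functions Theorem~\ref{LT} gives
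\[
\sum_{i\notin J}\big(bD_i^2-F_Y(x_i)\big)\ge-L_db^{-d/2}\int F_Y^{1+d/2}\ge-L_dMb^{-d/2}\sum_{j\in J}R_{x_j}^{-2}.
\]
Now $R_{x_j}\ge r_j(X)/2$, wherever the other particles are. Integrating over the frozen positions, we get
\[
\sum_{i\notin J}\av{F_{X_J}(x_i)}\le b\sum_{i\notin J}\|D_i\Psi\|^2+4L_dMb^{-d/2}\sum_{j\in J}\av{r_j^{-2}} .
\]
Each index belongs to $J$ with probability $1/2$, so averaging proves the lemma.
\end{proof}

\subsection{Proof of the nearest neighbour inequality for $d\ge3$}

Put $t=(d-2)/2$ and $k=(d+2)/(d-2)$. For a finite set $Y$ the balls $B(y,R_y)$, $y\in Y$, are disjoint. Define
\[
F_Y(x):=\begin{cases}kR_y^{-2}&\text{if }x\in B(y,R_y)\text{ for some }y\in Y,\\ \dist(x,Y)^{-2}&\text{otherwise.}\end{cases}
\]

\emph{Step 1. For all $f\in C_c^\infty(\R^d)$,}
\begin{equation}\label{multi}
\int\frac{|f|^2}{\dist(x,Y)^2}\le\frac1{t^2}\int|Df|^2+\int F_Y|f|^2 .
\end{equation}
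On $B(y,R_y)$ write $\rho=|x-y|=\dist(x,Y)$ and put $\xi(x)=t(x-y)(\rho^{-2}-R_y^{-2})$. Outside the balls put $\xi=0$. This vector field is continuous away from $Y$ and of order $1/\rho$ near $Y$. Its distributional divergence is therefore the pointwise one. On $B(y,R_y)$,
\[
\dv\xi-|\xi|^2=\frac{t^2}{\rho^2}-\frac{2t}{R_y^2}-\frac{t^2\rho^2}{R_y^4}\ge t^2\Big(\frac1{\rho^2}-\frac k{R_y^2}\Big).
\]
Expanding $\int\big|\nabla|f|+\xi|f|\big|^2\ge0$ and using Theorem~\ref{basic}(b), we find
\[
\int|Df|^2\ge\int(\dv\xi-|\xi|^2)|f|^2 ,
\]
and \eqref{multi} follows.\medskip

\emph{Step 2. Averaging.} A point outside all the balls has distance at least $R_y$ from its nearest point $y\in Y$. Hence
\[
\int F_Y^{1+d/2}\le\sum_{y\in Y}\Big(\frac{\omega_dk^{1+d/2}}{R_y^2}+\int_{|x|\ge R_y}\frac{\Id x}{|x|^{d+2}}\Big)=M\sum_{y\in Y}R_y^{-2},\qquad M=\omega_d\Big(k^{1+d/2}+\frac d2\Big).
\]
For fixed $X$ and $i$, choose a nearest neighbour of particle $i$. With probability $1/4$ this neighbour is frozen and $i$ is not. So $\IE\sum_{i\notin J}\dist(x_i,X_J)^{-2}\ge W/4$. We apply \eqref{multi} in each variable $x_i$, $i\notin J$, and then Lemma~\ref{split}. This yields
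\begin{equation}\label{three}
\frac14\av W\le\frac12\Big(\frac1{t^2}+b\Big)T+2L_dMb^{-d/2}\av W .
\end{equation}

\emph{Step 3. The constants.} With $s=4/(d+2)$ we have $\log k^{1+d/2}=-2s^{-1}\log(1-s)$, which is increasing in $s$. Thus $k^{1+d/2}\le5^{5/2}<56$. Stirling's bound $\Gamma(1+x)\ge\sqrt{2\pi x}\,(x/\e)^x$ gives
\[
\frac{\omega_d^2}{(2\pi)^d}=\frac1{2^d\,\Gamma(1+d/2)^2}\le\frac1{\pi d}\Big(\frac\e d\Big)^d .
\]
Therefore
\[
2L_dM\le\frac{8\,(56+d/2)}{\pi d(d+2)}\Big(\frac\e d\Big)^d\le10\Big(\frac\e d\Big)^d .
\]
Choose $b=150/d^2$. Since $\e^2/150<1/20$, we get $2L_dMb^{-d/2}\le10\cdot20^{-3/2}<1/8$. By \eqref{finite}, the last term of \eqref{three} can be absorbed on the left. As $t^{-2}\le36/d^2$, we arrive at
\[
\av W\le4\,\frac{36+150}{d^2}\,T=K_dT .
\]
This proves Theorem~\ref{hardy} for $d\ge3$.\qed

\subsection{Proof of the nearest neighbour inequality for $d=2$}\label{plane}

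Let $r_i'$ be the distance from particle $i$ to its second nearest neighbour, with $r_i'=\infty$ if $N=2$. We treat isolated pairs separately, as is done for a different purpose in \cite{GP}. Put
\[
W_{\rm pair}:=\sum_i\frac{1_{\{r_i'>2r_i\}}}{r_i^2},\qquad W':=\sum_i\frac1{(r_i')^2},\qquad\text{so that}\qquad W\le W_{\rm pair}+4W'.
\]

\emph{Step 1. One has $\av{W_{\rm pair}}\le9\,T$.} Fix $i\ne j$ and the set $Y$ of positions of the other $N-2$ particles. Let $\psi(x,y)$ be $\Psi$ as a function of $(x_i,x_j)=(x,y)$, and let $h$ be as in Lemma~\ref{tree}. Define
\[
G:=\{(x,y)\mid0<2|x-y|<\dist(x,Y)\},\qquad G':=\{(p,q)\mid0<|p-q|<\dist(p,Y)\}.
\]
For $k\in\{1,2,3\}$ and $a\in\Gamma_k$ consider the map
\[
\Theta_{k,a}:(x,y)\longmapsto(p,q)=(m+av,\,m+b_kv),\qquad m=\frac{x+y}2,\quad v=y-x .
\]
It is complex linear with determinant $b_k-a$. By \eqref{geo} its real Jacobian is $|b_k-a|^2\ge1/4$. Also by \eqref{geo}, $|p-x|\le|v|$ and $0<|p-q|\le|v|$. For $(x,y)\in G$ this gives
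\[
\dist(p,Y)>2|v|-|v|\ge|p-q| .
\]
So $\Theta_{k,a}$ maps $G$ into $G'$, and $\|h\circ\Theta_{k,a}\|_{L^2(G)}\le2\|h\|_{L^2(G')}$. The three paths have total length $3$. Lemma~\ref{tree} and Minkowski's inequality therefore imply
\[
\int_G\frac{|\psi(x,y)|^2}{|x-y|^2}\,\Id x\,\Id y\le9\int_{G'}|D_p\psi(p,q)|^2\,\Id p\,\Id q .
\]
We integrate over the other particles and sum over all ordered pairs $(i,j)$. The condition $(x_i,x_j)\in G$ says that $j$ is the nearest neighbour of $i$ and that $r_i'>2r_i$. So the left sides add up to $\av{W_{\rm pair}}$. The condition $(x_i,x_j)\in G'$ says that $j$ is the unique nearest neighbour of $i$, which for given $i$ holds for at most one $j$. So the right sides add up to at most $9\,T$.\medskip

\emph{Step 2. One has $\av{W'}\le4bT+8b^{-1}\av W$ for all $b>0$.} Let $F_Y(x)$ be the inverse square of the distance from $x$ to the second nearest point of $Y$, and $F_Y=0$ if $Y$ has fewer than two points. If $y$ is the nearest and $y'$ the second nearest point, then $2R_y\le|y-y'|\le2|x-y'|$. Hence $F_Y(x)\le\max\{|x-y|,R_y\}^{-2}$, and
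\[
\int F_Y^2\le\sum_{y\in Y}\int_{\R^2}\frac{\Id x}{\max\{|x|,R_y\}^4}=2\pi\sum_{y\in Y}R_y^{-2}.
\]
With probability $1/8$, the two nearest neighbours of particle $i$ are frozen and $i$ is not. Thus $\IE\sum_{i\notin J}F_{X_J}(x_i)\ge W'/8$. Lemma~\ref{split} with $M=2\pi$ and $L_2=1/(4\pi)$ gives the claim.\medskip

\emph{Step 3. Conclusion.} For $b=64$ the two steps yield
\[
\av W\le(9+1024)\,T+\tfrac12\av W .
\]
By \eqref{finite}, $\av W\le2066\,T$. This completes the proof of Theorem~\ref{hardy}.\qed

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
The condition $\kappa\le\kappa_d$ means $(1-\kappa)/K_d\ge\kappa C_d$. So Theorem~\ref{hardy} gives
\begin{equation}\label{key}
T_A(\Psi)\ge\kappa\big(T_A(\Psi)+C_d\av W_\Psi\big)\qquad\text{for all }\Psi\in\HH_\F\cap H^1_A .
\end{equation}
Suppose first that $V$ is bounded below. By \eqref{key}, the space $\DD_\F(A,V)$ is contained in $\DD_\F(A,\kappa C_dW+V)$. Applying \eqref{key}, Lemma~\ref{dom} and Proposition~\ref{BF} in this order, we find
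\[
Z_\F(T_A+V)\le Z_\F(\kappa T_A+\kappa C_dW+V)\le Z_\B(\kappa T_0+\kappa C_dW+V)\le Z_\F(\kappa T_0+V).
\]
This is \eqref{Z}.

Next let $\Psi\in\DD_\F(A,V)$ be normalized. By Theorems~\ref{basic}(b) and~\ref{hardy}, Corollary~\ref{lift} applies to $u=|\Psi|$, and $T_0(u)\le T_A(\Psi)$. The functions $w_mu$ lie in $\DD_\F(0,V)$ and their squared norms sum to one. Hence
\begin{align*}
E_\F(\kappa T_0+V)&\le\sum_m\big[\kappa T_0(w_mu)+\av V_{w_mu}\big]\\
&=\kappa\big(T_0(u)+C_d\av W_\Psi\big)+\av V_\Psi\le T_A(\Psi)+\av V_\Psi ,
\end{align*}
where we used \eqref{key} once more. This proves \eqref{E} for $V$ bounded below. The general case follows from \eqref{cut}.
\end{proof}

\section{Applications}\label{appl}

\subsection{Hardy inequalities and stability}

A lower bound for fermions without field now yields one with field, regardless of how it was proved.

\begin{coro}
Let $A$ be any vector potential.
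\begin{itemize}
\item[(a)] Let $U\ge0$ be a potential with $T_0(\Phi)\ge\av U_\Phi$ for all $\Phi\in\HH_\F\cap H^1$. Then $T_A(\Psi)\ge\kappa_d\av U_\Psi$ for all $\Psi\in\HH_\F\cap H^1_A$.
\item[(b)] Let $V_N$, $N\ge2$, be potentials with $E_\F(\kappa_dT_0+V_N)\ge-cN$ for all $N$. Then $E_\F(T_A+V_N)\ge-cN$ for all $N$.
\end{itemize}
\end{coro}

\begin{proof}
For (a), apply \eqref{E} with $\kappa=\kappa_d$ and $V=-\kappa_d\min\{U,n\}$, and let $n\to\infty$. Part (b) is immediate from \eqref{E}.
\end{proof}

\subsection{Densities of fermionic states}

Let $P$ be a symmetric probability density on $\R^{dN}$. The least kinetic energy of a mixed fermionic state with $N$-particle density $P$ is
\[
\mathcal T_A(P):=\inf\Big\{\sum_mT_A(\Phi_m)\;\Big|\;\Phi_m\in\HH_\F\cap H^1_A,\ \sum_m|\Phi_m|^2=P\Big\}\in[0,\infty].
\]
The problem of realizing $P$ by fermions arises in density functional theory. Bindini and De Pascale \cite{BD} solved it, by pure states with spin, for $N=2,3$ and $d=3,4$ when $P$ vanishes near $\Sigma$. For mixed states we obtain a complete answer. Put
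\[
\mathcal S(P):=\int|\nabla\sqrt P|^2+C_d\int WP,
\]
with $\mathcal S(P)=\infty$ if $\sqrt P\notin H^1$.

\begin{thm}
For every $P$ and every vector potential $A$,
\[
\mathcal T_0(P)\le\mathcal S(P)\le\kappa_d^{-1}\,\mathcal T_A(P).
\]
In particular, $\mathcal T_0(P)$ and $\mathcal S(P)$ agree up to an absolute factor. For $d\ge3$, $\mathcal T_0(P)$ is finite if and only if $\sqrt P\in H^1$. For $d=2$ one needs in addition $\int|x_1-x_2|^{-2}P<\infty$.
\end{thm}

\begin{proof}
The first inequality is Corollary~\ref{lift} with $u=\sqrt P$. For the second, let $\sum_m|\Phi_m|^2=P$ with $\sum_mT_A(\Phi_m)<\infty$, and put $u_n=(\sum_{m\le n}|\Phi_m|^2)^{1/2}$. By the Cauchy--Schwarz inequality and Theorem~\ref{basic}(b), $T_0(u_n)\le\sum_mT_A(\Phi_m)$. Since $u_n\to\sqrt P$ in $L^2$, the same bound holds for $T_0(\sqrt P)$. Theorem~\ref{hardy} gives $\int WP\le K_d\sum_mT_A(\Phi_m)$, and the second inequality follows.

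By symmetry, $\int WP$ is finite if and only if $\int|x_1-x_2|^{-2}P$ is. For $d\ge3$ this follows from $\sqrt P\in H^1$ by Hardy's inequality in $x_1$.
\end{proof}

\subsection{Several species and spin}\label{spin}

Divide $\{1,\dots,N\}$ into species, and let each species have its own vector potential. Let $\HH_\F$ and $\HH_\B$ now consist of the functions that are antisymmetric, respectively symmetric, within each species. Potentials need only be invariant under permutations within each species.

\begin{thm}
The inequalities \eqref{E} hold in this setting, for the same values of $\kappa$. They also hold for fermions with any finite number $q$ of spin states, provided the Hamiltonian does not act on the spin.
\end{thm}

\begin{proof}
Let $W$ be the sum of the nearest neighbour potentials of the species. Let $w$ be the tensor product of their phases from the proof of Proposition~\ref{phase}. A species with a single particle contributes $0$ to $W$ and the factor $1$ to $w$. Then Proposition~\ref{phase} holds for these $w$ and $W$, and Corollary~\ref{lift} and Proposition~\ref{BF} follow as before. Theorem~\ref{hardy} is applied to each species with the others held fixed. In Lemma~\ref{dom} one replaces $\mathcal C$ by the product of the corresponding sets for the species. The proof of Theorem~\ref{main} is then unchanged.

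The space $\bigwedge^NL^2(\R^d;\IC^q)$ is the orthogonal sum of the sectors with fixed numbers of particles in each spin state. Each sector is unitarily equivalent to a space $\HH_\F$ with at most $q$ species, and the forms respect this decomposition. The partition functions of the sectors add up, and the ground state energy is the minimum over the sectors.
\end{proof}

\appendix

\section{Magnetic forms and semigroups}

\begin{thm}\label{basic}
Let $a\in L^2_{\rm loc}(\R^n;\R^n)$ and $t_a(f)=\|(-\ii\nabla-a)f\|^2$, defined for all $f\in L^2(\R^n)$ with $(-\ii\nabla-a)f\in L^2$.
\begin{itemize}
\item[(a)] The form $t_a$ is closed, and $C_c^\infty(\R^n)$ is a core for it.
\item[(b)] For $f$ in its domain, $|f|\in H^1(\R^n)$ and $|\nabla|f||\le|(-\ii\nabla-a)f|$ almost everywhere.
\item[(c)] Let $U$ be real and bounded, let $\kappa>0$, and let $H_a$ be the operator of the form $\kappa t_a+U$. Then $|\e^{-sH_a}f|\le\e^{-sH_0}|f|$ almost everywhere, for all $s>0$ and $f\in L^2(\R^n)$.
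\end{itemize}
\end{thm}

See \cite{Si79}, and \cite[Sections~7.20--7.22]{LL} for (a) and (b). We use this with $a=A$ and with $a(X)=(A(x_1),\dots,A(x_N))$.

\section{Monotone convergence of forms}

\begin{thm}\label{mono}
Let $q_1\le q_2\le\dots$ be closed forms on a Hilbert space that are bounded below. Let $q=\sup_nq_n$, defined wherever the supremum is finite. Then $q$ is closed, and at every positive time the semigroups of the $q_n$ converge strongly to that of $q$. Here the semigroup of $q$ is extended by zero to the orthogonal complement of the domain of $q$.
\end{thm}

This version, which does not require a dense domain, is proved in \cite{Si78}.

\section{The magnetic Lieb--Thirring inequality}

\begin{thm}\label{LT}
Let $A\in L^2_{\rm loc}(\R^d;\R^d)$ and $0\le F\in L^{1+d/2}(\R^d)$. The sum of the moduli of the negative eigenvalues of $(-\ii\nabla-A)^2-F$ is at most
\[
L_d\int_{\R^d}F^{1+d/2},\qquad L_d:=\frac{4\,\omega_d}{(d+2)(2\pi)^d}.
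\]
Consequently, $\sum_i(D_i^2-F(x_i))\ge-L_d\int F^{1+d/2}$ on antisymmetric functions of any number of variables.
\end{thm}

The constant $L_d$ is twice the semiclassical one and is due to Hundertmark, Laptev and Weidl \cite{HLW}. Smaller constants are known, but we do not need them.

\end{document}
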